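\documentclass[12pt]{amsart}
\usepackage{amssymb}
\calclayout

\newcommand{\kk}{\Bbbk}
\newcommand{\ot}{\otimes}
\newcommand{\rk}{\operatorname{rk}}
\newcommand{\im}{\operatorname{im}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\RHom}{\operatorname{RHom}}
\newcommand{\Cone}{\operatorname{Cone}}
\newcommand{\coh}{{\operatorname{coh}}}
\newcommand{\D}{{\mathcal D}}
\newcommand{\E}{{\mathcal E}}
\newcommand{\K}{{\mathcal K}}
\newcommand{\A}{{\mathcal A}}
\newcommand{\W}{{\mathcal W}}
\renewcommand{\O}{{\mathcal O}}
\renewcommand{\P}{{\mathbb P}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\La}{\Lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\dd}{\mathfrak d}
\newcommand{\du}{\mathsf D}
\newcommand{\oM}{\overline M}
\newcommand{\rarrow}{\longrightarrow}

\newenvironment{thm}[1]{\par\smallskip{\sffamily #1.}\slshape}{\par\smallskip}
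\newenvironment{rem}[1]{\par\smallskip{\sffamily #1}}{\par\smallskip}
\newcommand{\pr}[1]{\textit{#1}:}
\newcommand{\Qed}{\qed\par\smallskip}

\begin{document}
\title[Exceptional objects on projective spaces]
{All exceptional objects in $\D^b_\coh(\P^m)$ are shifts of \\
 stable vector bundles, in every characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}

Fix a field $\kk$ of any characteristic, and put $\D=\D^b_\coh(\P^m_\kk)$
and $n=m+1$. Recall that $E\in\D$ is \emph{exceptional} when
$\RHom(E,E)=\kk$. Exceptional objects $E_1,E_2,\dots$ form an
\emph{exceptional collection} when $\RHom(E_i,E_j)=0$ for $i>j$. The
collection is \emph{full} if it generates $\D$, and \emph{strictly
exceptional} if all the complexes $\RHom(E_i,E_j)$ have cohomology in
degree $0$ only.

The braid group on $n$ strings acts on full exceptional collections by
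mutations. We call the collections in the orbit of $\O(1),\dots,\O(n)$,
and also their members, \emph{constructible}. By~\cite{GR,Bon},
constructible collections are strictly exceptional and consist of vector
bundles. For two neighbours $E,E'$ in such a collection and
$W=\Hom(E,E')$, the left and right mutations replace the pair with
$(L_EE',E)$ and $(E',R_{E'}E)$, where
\begin{equation}\label{mut}
\begin{gathered}
 0\rarrow L_EE'\rarrow W\ot E\rarrow E'\rarrow0,\\
 0\rarrow E\rarrow W^*\ot E'\rarrow R_{E'}E\rarrow0
\end{gathered}
\end{equation}
are exact sequences. The full twist, which is a central element and a
product of left mutations, acts by tensoring with $\O(-n)$.

Positselski~\cite{Pos} proved that a full strictly exceptional collection
on a smooth projective variety $X$ with $\rk K_0(X)=\dim X+1$, over any
field, consists of shifted vector bundles. For $X=\P^m$ one would like to
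remove the words ``strictly'' (as predicted by the conjecture
of~\cite{BP}) and ``full'', and to know that the bundles are stable. Over
$\C$, all this is classical for $\P^2$ \cite{Dr,GR}. On $\P^3_\C$,
exceptional bundles are stable by a theorem of Zube~\cite{Zu}, and
Nordskova and Van den Bergh~\cite{NV}, continuing the work of
Nogin~\cite{No} and Polishchuk~\cite{Pol}, showed that full exceptional
collections are constructible up to shifts. In higher dimensions,
Brambilla~\cite{Br} proved the stability of exceptional Steiner bundles.
We settle all three questions for every $m$ and every field.

\begin{thm}{Theorem}
Let $\kk$ be an arbitrary field.

\textup{(a)} Every exceptional object of $\D^b_\coh(\P^m_\kk)$ is a shift
of a constructible vector bundle.

\textup{(b)} If $E$ is an exceptional bundle on $\P^m_\kk$, then
$\Hom(F,E/F)\ne0$ for every coherent subsheaf $F$ different from $0$
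and~$E$.

\textup{(c)} Every exceptional bundle on $\P^m_\kk$ is geometrically slope
stable. In positive characteristic, so are all its Frobenius pull-backs.
\end{thm}

Part (b) says more than stability: it shows that an exceptional bundle is
either torsion or torsion-free for every torsion pair in the category of
coherent sheaves. Knowing stability at all primes, we also find that the
list of exceptional bundles is the same over all fields.

\begin{thm}{Corollary}
Every exceptional bundle on $\P^m_\kk$ is obtained by base change from a
vector bundle on $\P^m_\Z$ whose restrictions to all the fibers over
$\operatorname{Spec}\Z$ are exceptional. The latter bundle is unique up to
isomorphism.
\end{thm}

Our arguments use the symmetries of $\P^m$, and we prove nothing about the
other varieties considered in~\cite{Pos}. Neither do we treat tilting
complexes with non-exceptional summands.

Part (a) is proved in Section~2 by simplifying an object with spherical
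twists. This general strategy is familiar from~\cite{IU} and~\cite{NV},
and the use of gradings to measure words in a free group of twists
appears in Licata's paper~\cite{Li}. Parts (b) and (c) come from an
irreducible action of a quantum loop algebra on the sections of an
exceptional bundle. The $R$-matrix technique behind the irreducibility is
due to Kang, Kashiwara, Kim and Oh~\cite{KKKO}, and mutations turn out to
correspond to the reflections of strong duality data of Kashiwara, Kim, Oh
and Park~\cite{KKOP}. These papers treat quantum affine algebras in
characteristic zero, so we include proofs of the versions that we need.

\section{Reduction to Constructible Bundles}

The case of $\P^1$ being well known, we assume that $n\ge3$.
Constructible bundles are defined over the prime field, and $\Hom$
commutes with field extensions. Hence it suffices to prove the Theorem over
an extension of $\kk$, and we assume $\kk$ algebraically closed.

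Let $V=H^0(\O(1))$, let $\La$ be the exterior algebra of $V^*$, and let
$\K$ be the homotopy category of bounded complexes of finitely generated
free graded right $\La$-modules. Number the free modules $S_c$ of rank
one so that $\Hom(S_c,S_{c'})=\La^{c'-c}$, and let $\langle a\rangle$ be
the shift taking $S_c$ to $S_{c+a}$. We write an object as
$M=\bigoplus_cM_c\ot S_c$, where the vector spaces $M_c$ carry the
cohomological grading. Its differential is an element
$\delta\in\End(\oM)\ot\La$, where $\oM=\bigoplus_cM_c$. The residue of $c$
modulo $n$ is called the \emph{colour} of $M_c$. A complex is
\emph{minimal} if the $\La^0$-component of $\delta$ vanishes. Every complex
has a unique minimal model, whose spaces $M_c$ are the cohomology of this
component.

Beilinson's theorem~\cite{Be} identifies $\D$ with the subcategory of $\K$
generated by $S_1,\dots,S_n$, these objects corresponding to the
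constructible collection $\Omega^m(m),\dots,\Omega^1(1),\O$. Since $\La$
is a Frobenius algebra, one has
$\RHom(M,N)^*=\RHom(N,M\langle n\rangle)$. Thus for each colour $j$ the
family $\{S_c\}_{c\equiv j}$ is spherical, and the functors
\begin{equation}\label{twist}
\begin{aligned}
 T_jM&=\Cone\Bigl(\,\bigoplus\nolimits_{c\equiv j}
        \RHom(S_c,M)\ot S_c\rarrow M\Bigr),\\
 T_j^{-1}M&=\Cone\Bigl(M\rarrow\bigoplus\nolimits_{c\equiv j}
        \RHom(S_{c-n},M)\ot S_c\Bigr)[-1]
\end{aligned}
\end{equation}
are mutually inverse autoequivalences commuting with $\langle n\rangle$
\cite{ST,AL}. Here $\RHom$ is just the complex of homomorphisms. Let the
free group $G$ on $g_1,\dots,g_n$ act by $g_j\mapsto T_j$.

\begin{thm}{Proposition 1}
Every exceptional object of $\D$ is isomorphic in $\K$ to a shift of
$w(S_c)$, for some $w\in G$ and $c\in\Z$.
\end{thm}

\pr{Proof}
For $M\in\K$ consider the complex
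$$
 \E(M)=\bigoplus_{l\in\Z}\RHom(M,M\langle ln\rangle)
 =\bigoplus_{k\equiv c'-c}\Hom(M_c,M_{c'})\ot\La^k
$$
with the differential $[\delta,-]$; the signs come from the cohomological
grading only. Call $M$ \emph{spherical} if the cohomology of $\E(M)$ is
two-dimensional. It is then spanned by the identity ($l=0$) and the dual
class ($l=1$). Exceptional objects of $\D$ are spherical, because only the
summands with $l=0,1$ are present for them. The twists preserve
sphericity.

\emph{Step 1: weights.}
Write $V^*=\kk e\oplus\kk f\oplus V'$ and let $\La'$ be the exterior
algebra of $V'$. Give $e$, $f$, $V'$ the weights $1$, $-1$, $0$. Let $s$
be the automorphism of $\La$ which fixes $V'$ and takes $e$ to $f$ and $f$
to $-e$. A complex $M$ is \emph{balanced} if $\oM$ is graded by weights
lying in $\Z$ or in $\Z+\frac12$, the differential has weight $0$, and $M$
has an $s$-semilinear automorphism $\theta$ reversing the weights. This
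property is preserved by the functors~\eqref{twist} and by passing to
minimal models.

A minimal complex $M$ representing an exceptional object can be made
balanced. Indeed, let $H$ be the automorphism group of the bigraded module
underlying $M$. Since $\Hom^1(M,M)=0$, the $H$-orbit of $\delta$ is open
in the scheme of all differentials. The same applies to the translates of
$\delta$ by the connected group $GL(V)$, so all of them lie in one orbit.
In particular, the stabilizer of $\delta$ in $H\rtimes\mathbb G_m$, where
$\mathbb G_m$ acts by the weights, maps onto $\mathbb G_m$. So does some
one-parameter subgroup of the stabilizer. This gives a grading of $M$ by
rational weights, which lie in one coset of $\Z$ because $M$ is
indecomposable. The $s$-semilinear endomorphisms of $M$ up to homotopy
form a one-dimensional space, spanned by an automorphism $\theta$. We can
therefore choose $\theta$ homogeneous, and after adding a constant to the
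weights it reverses them.

From now on $M$ is minimal, spherical and balanced. The cohomology of
$\E(M)$ has weight $0$. Let $u\ge0$ be the largest weight in $\oM$, and
let $M_+$ and $M_-$ be the subspaces of weights $u$ and $-u$.

\emph{Step 2: the space $M_+$ has a single colour.}
Let $\delta_\pm\in\End(M_\pm)\ot\La'$ be the corresponding components
of $\delta$. They have square zero, and $\theta$ induces an isomorphism
of complexes $M_-\ot\La'\simeq M_+\ot\La'$. The part of $\E(M)$ of weight
$2u+1$ lies in $\Hom(M_-,M_+)\ot e\La'$. Using $\theta$, we identify it
with
\begin{equation}\label{top}
 \bigoplus_{k\equiv c'-c}\Hom(M_{+,c},M_{+,c'})\ot(e\La')^k,
\end{equation}
with the differential $[\delta_+,-]$. This complex is acyclic.

Suppose that $\delta_+\ne0$, and let $k\ge1$ be the least exterior degree
occurring in it. For a linear form $\lambda$ on $V'$, let $\partial$ be
the even derivation of $\La$ which kills $e,f$ and takes $v\in V'$ to
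$\lambda(v)e$. Applying $\partial$ to the equation $\delta_+^2=0$, we see
that $\partial\delta_+$ is a cocycle in~\eqref{top}. For a suitable
$\lambda$ it has a nonzero term of exterior degree $k$. But all terms of
a coboundary have exterior degree greater than $k$. This contradiction
shows that $\delta_+=0$, so the space~\eqref{top} itself vanishes. As
$(e\La')^k\ne0$ for $0<k<n$, only one colour $j$ occurs in $M_+$.

If $u=0$, then $\oM=M_+$. Let $c$ and $c'$ be the least and the greatest
index present. The summand of $\E(M)$ with $ln=c-c'$ is
$\Hom(M_c,M_{c'})$ with zero differential. Hence $c=c'$ and $\dim\oM=1$,
that is, $M$ is a shift of $S_c$.

\emph{Step 3: descent.}
Assume that $u>0$. It suffices to show that $T_j$ or $T_j^{-1}$ decreases
the pair $(u,\dim M_+)$ in the lexicographic order.

By Step~2, the complex $\bigoplus_{c\equiv j}\RHom(S_c,M)\subset\oM\ot\La$
has no weights above $u$. Its part of weight $u$ is
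$$
 P=M_+\oplus Z\oplus(M_+\ot\La^n),
$$
where $Z$ consists of the terms of weight $u-1$ in $\oM$ tensored with
$e\La'$. The differential of $P$ is lower triangular. It makes $Z$ a
complex and induces maps
$$
 \alpha\colon M_+\rarrow H(Z),\qquad
 \beta\colon H(Z)\rarrow M_+\ot\La^n\simeq M_+ .
$$
By~\eqref{twist}, the minimal models of $T_jM$ and $T_j^{-1}M$ have no
generators of weight above $u$, and their spaces of generators of weight
$u$ are the cohomology of $\Cone\beta$ and of $\Cone\alpha$, respectively.
So we must prove that $H(Z)\ne0$, and that $\beta$ is injective or
$\alpha$ is surjective.

Denote by $\oM^w$ the subspace of weight $w$. The part of $\E(M)$ of
weight $2u$ consists of the terms of appropriate colours in
\begin{gather*}
 \Hom(M_-,M_+)\ot(\La^0\oplus\La^n),\\
 \Hom(M_-,\oM^{u-1})\ot e\La',\qquad \Hom(\oM^{1-u},M_+)\ot e\La'.
\end{gather*}
It maps the analogue $P_-$ of $P$ in weight $-u$ to $P$. The pairing
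$e\La'\ot f\La'\to\La^n$ is perfect, and $\theta\colon P_-\simeq P$ is
lower triangular with equal first and last diagonal entries. So this part
of $\E(M)$ gets identified with the subcomplex of $\End(P)$ formed by all
the matrices
\begin{equation}\label{matrices}
 \begin{pmatrix} a&0&0\\ \xi&0&0\\ b&\eta&a\end{pmatrix}.
\end{equation}
This subcomplex is acyclic, since $2u\ne0$.

If $Z$ had a contracting homotopy $h$, then $1-[d_P,h]$ would be a cocycle
of the form~\eqref{matrices} with $a=1$. All coboundaries have $a=0$, so
we conclude that $H(Z)\ne0$. Next, filter the matrices by the distance
from the diagonal. The first page of the spectral sequence is
$$
 \End M_+\rarrow\Hom(M_+,H(Z))\oplus\Hom(H(Z),M_+)\rarrow\End M_+,
$$
with the maps $a\mapsto(\alpha a,\pm a\beta)$ and
$(\xi,\eta)\mapsto\beta\xi\pm\eta\alpha$. No later differential touches
the middle term, so the sequence is exact there. Suppose that
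$\beta\zeta=0$ for a homogeneous $\zeta\ne0$. For every homogeneous
$\lambda\in M_+^*$ the pair $(\zeta\lambda,0)$ is a cocycle. Hence
$\zeta\lambda=\alpha a$ with $a\beta=0$, which gives $\lambda\beta=0$.
Thus $\beta=0$. The same argument now applies to every $\zeta$ and shows
that $\alpha$ is surjective. \Qed

It remains to find out which of the objects $w(S_c)$ lie in $\D$. A
\emph{Hurwitz basis} of $G$ is a sequence $h_1,\dots,h_n$ obtained from
$g_1,\dots,g_n$ by the moves
$(h_j,h_{j+1})\mapsto(h_jh_{j+1}h_j^{-1},h_j)$ and their inverses. In such
a basis, a conjugate of a generator is written uniquely as a reduced word
$wh_iw^{-1}$. The following fact is a form of the description of the gaps
between simple geodesics; compare~\cite{Mc}.

\begin{thm}{Lemma 1}
Let $g$ be a conjugate of one of the $g_j$ which belongs to no Hurwitz
basis. Then there are a Hurwitz basis and integers $0<k<n$ and $a\ne0,-1$
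such that, for the reduced expression $g=wh_iw^{-1}$, the word $wh_i$
begins with $(h_{k+1}\dotsm h_n)^a$ followed by a letter $h_j^{\pm1}$ with
$j\le k$.
\end{thm}

\pr{Proof}
View $G$ as the fundamental group of a disc with $n$ holes, with a base
point $o$ on the outer boundary. Hurwitz bases are the bases dual to
systems of $n$ disjoint cuts joining the holes to the outer boundary.
Choose a hyperbolic metric with geodesic boundary. The element $g$
corresponds to a geodesic $\gamma$ going from $o$ perpendicularly to the
boundary of a hole. If $\gamma$ were simple, there would be a system of
cuts missing it, and $g$ would belong to the dual basis.

So follow $\gamma$ until it first meets itself. We get a noncontractible
simple loop joined to $o$ by a simple arc. For a suitable system of cuts
it represents $h^{\pm1}$, where $h=h_{k+1}\dotsm h_n$ and $0\le k<n$. In
the universal cover, the lift $\tilde\gamma$ starting at $\tilde o$
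crosses $h\tilde\gamma$. A geodesic crossing the axis of $h$ is disjoint
from its translates by $h$. Therefore $\tilde\gamma$ lies strictly on one
side of the axis. In particular $k>0$, as otherwise the axis would contain
$\tilde o$.

The axis crosses the lifts of the cuts $k+1,\dots,n$ periodically. Between
two successive crossings it has other cuts on the side of $\tilde o$ only
when it passes from the cut $n$ to the cut $k+1$. There it has on this
side a point $h^a\tilde o$, followed by the cuts $1,\dots,k$. Consequently
$wh_i$ begins with some $h^a$ followed by a letter of index at most $k$,
and $\tilde\gamma$ ends between $h^a\tilde o$ and $h^{a+1}\tilde o$. For
$a=0$ or $-1$ the endpoints of $\tilde\gamma$ and $h\tilde\gamma$ do not
alternate, so these values are excluded. \Qed

\begin{thm}{Proposition 2}
If $w(S_c)$ belongs to $\D$, then it is a shift of a constructible bundle.
\end{thm}

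\pr{Proof}
For $g=wg_iw^{-1}$ put $S(g)=w(S_i)$. As $T_iS_i=S_{i-n}[1]$, this object
is well defined up to the shifts $[a]$ and $\langle ln\rangle$. The
element $g$ acts as the twist in the family of objects
$S(g)\langle ln\rangle$. For an exceptional pair $(E,E')$ in $\D$ one has
$\RHom(E\langle ln\rangle,E')=0$ when $l\ne0$, so the twist in $E$ takes
$E'$ to $L_EE'[1]$. By induction, the objects attached to a Hurwitz basis
form a constructible collection up to the above shifts. Thus it suffices
to prove that $g$ belongs to a Hurwitz basis whenever some
$S(g)\langle ln\rangle$ lies in $\D$.

The formulas~\eqref{twist} define $M=w(S_c)$ over $\Z$. The condition
$M\in\D$ means that the complexes of free abelian groups $M_{c'}$ with
$c'\notin[1,n]$, taken with the $\La^0$-component of the differential,
become acyclic over $\kk$. Then they are acyclic over $\C$ as well. So we
may assume that $\kk=\C$.

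We use two facts about the Yangian $Y$ of $\mathfrak{sl}_n$
\cite[Chapter~12]{CP}, \cite{Kn}. First, the Grothendieck ring of
finite-dimensional $Y$-modules is the polynomial ring on the classes of
the fundamental modules. Second, there are evaluation modules $Y_c$,
$c\in\Z$, on the space $V^*$, with parameters in an arithmetic
progression, such that the symmetric tensors form a submodule of
$Y_{c+1}\ot Y_c$. Hence $\La_{c'c}=\Hom(S_c,S_{c'})$ is a quotient module
of $Y_{c'-1}\ot\dots\ot Y_c$, and compositions are $Y$-linear. For
$0<c'-c<n$ these are pairwise nonisomorphic fundamental modules, and for
$c'-c=0,n$ they are trivial.

Call a complex equivariant if the $M_c$ are graded $Y$-modules and the
components $M_c\to M_{c'}\ot\La_{c'c}$ of $\delta$ are $Y$-linear. Both
constructions~\eqref{twist} preserve equivariance, the second one because
the canonical tensors of the perfect pairings
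$\La_{cb}\ot\La_{b,c-n}\to\C$ are invariant. Let $\A$ be the polynomial
ring over $\Z$ in variables $x_{jk}$, for $1\le j\ne k\le n$. Map the
Grothendieck ring to $\A$ so that a fundamental module $\La_{c'c}$ goes to
$x_{jk}$, where $j$ and $k$ are the colours of $c$ and $c'$. An
equivariant complex then has a class $\sum_c[M_c]e_c$ in the free
$\A[t^{\pm1}]$-module with the basis $e_1,\dots,e_n$; here $[M_c]$ is the
Euler characteristic and $e_{c-n}=te_c$. On the classes, $g_j$ and
$g_j^{-1}$ act as the mutually inverse operators $1-e_j\eps_j$ and
$1-t^{-1}e_j\eps_j$, where the linear forms $\eps_j$ are given by
\begin{equation}\label{gram}
 \eps_j(e_k)=x_{jk}\ \ (j<k),\qquad \eps_j(e_j)=1+t,\qquad
 \eps_j(e_k)=tx_{jk}\ \ (j>k).
\end{equation}
Our assumption implies that the vector $v(g)=w(e_i)$, which is defined up
to a factor $\pm t^b$, lies in $t^b\A^n$ for some $b$.

This description is the same in every Hurwitz basis. Indeed, a Hurwitz
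move at $j$ replaces the pairs $(e_j,\eps_j)$, $(e_{j+1},\eps_{j+1})$ with
$$
 (e_{j+1}-x_{j,j+1}e_j,\ \eps_{j+1}-x_{j+1,j}\eps_j),\qquad(e_j,\eps_j).
$$
We get a basis of $\A^n$ for which~\eqref{gram} holds with the variables
\begin{gather*}
 x'_{j,j+1}=-x_{j+1,j},\quad x'_{j+1,j}=-x_{j,j+1},\quad
 x'_{k,j+1}=x_{kj},\quad x'_{j+1,k}=x_{jk},\\
 x'_{kj}=x_{k,j+1}-x_{kj}x_{j,j+1},\qquad
 x'_{jk}=x_{j+1,k}-x_{j+1,j}x_{jk},
\end{gather*}
where $k\ne j,j+1$ and the other variables are unchanged. These again
generate $\A$ freely. The inverse move is similar.

Suppose that $g$ belongs to no Hurwitz basis, and pass to the basis of
Lemma~1, with its vectors and variables. Write
$v(g)=h_{j_1}^{a_1}\dotsm h_{j_l}^{a_l}(e_{j_{l+1}})$, where $a_r\ne0$ and
$j_r\ne j_{r+1}$. One has $h_j^a=1-[a]e_j\eps_j$ with
$[a]=(1-(-t)^a)/(1+t)$. Induction on $l$ shows that, if an index $j$ first
occurs as $j_p$, then the $j$-th coordinate of $v(g)$ has degree $l+1-p$
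in the variables $x$, with the leading form
$\pm\prod_{r=p}^l[a_r]\eps_{j_r}(e_{j_{r+1}})$. Comparing with the
$j_1$-th coordinate and using $v(g)\in t^b\A^n$, we see that
$$
 \prod\nolimits_{r<p}[a_r]\,\eps_{j_r}(e_{j_{r+1}})
$$
does not involve $t$. Take for $j$ the index from Lemma~1. The product is
then a monomial in the $x$'s multiplied by $t^a$ if $k<n-1$ and $a>0$, by
$t^{a+1}$ if $k<n-1$ and $a<0$, and by $t[a]$ if $k=n-1$. Since
$a\ne0,-1$, each case gives a contradiction. \Qed

\section{Reduction to a Problem on Quantum Groups}

Extending $\kk$ once more, we assume that it contains a field of Laurent
series $\kk_0((q^{-1}))$ over its prime field. Let $U$ be the quantum loop
algebra of $\mathfrak{gl}_n$ over $\kk$ with parameter $q$, obtained by
base change from Lusztig's integral form~\cite{Lu}. It has Chevalley
generators $X_i^\pm$, $i\in\Z/n$, with
$$
 \Delta X_i^+=X_i^+\ot1+K_i\ot X_i^+,\qquad
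 \Delta X_i^-=X_i^-\ot K_i^{-1}+1\ot X_i^-.
$$
By a \emph{module} we mean a finite-dimensional $U$-module graded by the
weight lattice $\Z^n$. The diagonal torus $T\subset GL(V)$ acts on every
module, and the $K_i$ act as elements of $T$. We denote by $M_z$ the
module $M$ with the operators $X_0^\pm$ multiplied by $z^{\pm1}$.

Choose a basis $x_1,\dots,x_n$ of $V$, and make $V$ the vector
representation: $X_i^+x_{i+1}=x_i$ and $X_i^-x_i=x_{i+1}$. Put
$V(l)=V_{q^{2l}}$. One checks at once that the vectors
$x_i\ot x_j-q\,x_j\ot x_i$ with $i<j$ span a submodule of $V(l+1)\ot V(l)$.

From now on we conjugate the coproduct by the operator which acts on
tensors of weights $(\mu,\nu)$ as $q^{\sum_{i<j}\mu_i\nu_j}$. This does
not change the monoidal category of modules up to isomorphism. It has two
consequences. The generators now satisfy
\begin{equation}\label{skew}
 \Delta X=X\ot\tau+\tau'\ot X,\qquad \tau,\tau'\in T,
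\end{equation}
and the submodule above is now spanned by the tensors $x\ot y-y\ot x$.
Hence the ordinary symmetric power $\Hom(\O(i),\O(j))$ becomes a quotient
module of $V(j-1)\ot\dots\ot V(i)$, and compositions are morphisms of
modules. This module is simple in any characteristic: its weight spaces
are lines, and the generators connect them with coefficients which are
nonzero $q$-integers up to powers of $q$.

The next statement extends this to all constructible bundles.

\begin{thm}{Main Lemma}
Let $E$ be the last member of a collection obtained from
$\O(1),\dots,\O(n)$ by left mutations. Then for all large $l$ the spaces
$\Hom(E,\O(l))$ carry structures of simple modules such that the
multiplications
$$
 V(l)\ot\Hom(E,\O(l))\rarrow\Hom(E,\O(l+1))
$$
are morphisms of modules.
\end{thm}

\pr{Proof of Theorem}
Part (a) follows from Propositions 1 and~2.

To prove (b), apply (a) to the exceptional bundle $E^*$. By mutations we
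can make it the last member of a constructible collection. Any braid
becomes positive after multiplication by a high power of the full twist.
So, after tensoring $E$ with a line bundle, Main Lemma applies to $E^*$,
and the spaces $H^0(E(l))$ are simple modules for large $l$. In
particular, $E$ is $T$-equivariant.

Let $F\subset E$ satisfy $\Hom(F,E/F)=0$. Then $F$ is an isolated point of
the Quot scheme, so it is invariant under the connected group $T$. Let $X$
be a Chevalley generator. Multiplying it by an element of $T$, we can
assume that $\tau'=1$ in~\eqref{skew}. For $x\in V(l)$ and
$\sigma\in H^0(F(l))$ we have
$$
 X(x\sigma)=X(x)\,\tau(\sigma)+x\,X(\sigma)\equiv x\,X(\sigma)
 \pmod{H^0(F(l+1))}.
$$
Hence the maps $H^0(F(l))\to H^0((E/F)(l))$ induced by $X$ define a
morphism of sheaves $F\to E/F$. It is zero, so these maps vanish for large
$l$. Thus $H^0(F(l))$ is a submodule of $H^0(E(l))$ for large $l$, and
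$F=0$ or $F=E$.

For (c), apply (b) to the maximal destabilizing subsheaf; this shows that
$E$ is slope semistable. The semistable sheaves of slope $\mu(E)$, taken
modulo sheaves supported in codimension at least two, form an abelian
category of finite length. As $E$ is reflexive, its endomorphism ring in
this category is still $\kk$. Choose a simple subobject $Q\subset E$, and
let $F$ be the saturated subsheaf representing the largest subobject all
of whose composition factors are isomorphic to $Q$. Then $\Hom(F,E/F)=0$,
so $F=E$. The composition $E\twoheadrightarrow Q\hookrightarrow E$ is
nonzero, hence invertible, and $E$ is stable.

Finally, by a theorem of Mehta and Ramanathan~\cite[Theorem~2.1]{MR},
Frobenius pull-back preserves slope stability on any smooth polarized
variety with $\mu_{\max}(\Omega^1)<0$. This condition holds for $\P^m$,
since $\Omega^1\subset\O(-1)^n$. \Qed

\pr{Proof of Corollary}
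The sequences~\eqref{mut} can be formed over $\Z$, because on every fiber
the higher $\Ext$ groups vanish and the sequences are exact sequences of
bundles. This gives the existence. Let $E$ and $E'$ be two models of the
same bundle. The perfect complex $\RHom(E,E')$ of abelian groups becomes
$\kk$ after tensoring with $\kk$. Hence it has a direct summand $\Z$ in
degree $0$. A generator of this summand is a morphism $E\to E'$ which is
nonzero on every fiber. By (c), the restrictions of $E$ and $E'$ to any
fiber are stable bundles of the same slope, so the morphism is an
isomorphism. \qed

\section{The Proof of Main Lemma}

Let $\du M$ and $\du^{-1}M$ be the two duals of a module $M$, so that
there are evaluation and coevaluation morphisms $\du M\ot M\to\kk$ and
$\kk\to M\ot\du M$. Let $\W$ be the smallest class of modules containing
all the $V(l)$ and closed under tensor products, duals and nonzero
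subquotients. All the modules below lie in $\W$.

The universal $R$-matrix provides isomorphisms
$M_z\ot N\simeq N\ot M_z$, given by formal series, which are natural and
multiplicative in each argument \cite[Chapters 4 and 32]{Lu}. It is
defined over our field $\kk$. Indeed, it is built from a pair of dual
bases, and the Gram matrix of the canonical basis has entries in
$\Z[[q^{-1}]]$ and is the identity modulo $q^{-1}$
\cite[Theorem~14.2.3]{Lu}. So the $R$-matrix and its identities are
defined over $\Z((q^{-1}))$. Inverting the $R$-matrix of the pair $(N,M)$
gives a second family of isomorphisms with the same properties.

For $M=N=V$ an intertwiner is unique up to a scalar. It is Jimbo's
operator~\cite{Ji}, which acts as $z-q^2$ and $1-q^2z$ on the two
$U_q(\mathfrak{gl}_n)$-summands of $V\ot V$. So in this case both families
are scalar multiples of one rational operator. This property passes to
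tensor products and subquotients. It also passes to duals, whose
$R$-matrices are obtained by inversion and partial transposition.
Therefore it holds for all $M,N\in\W$.

Normalize the rational operator $r_{M,N}(z)$ to be regular and nonzero at
$z=1$. Its value $r_{M,N}\colon M\ot N\to N\ot M$ at $z=1$ is a morphism
of modules, defined up to a scalar. The product
$r_{N,M}(z^{-1})r_{M,N}(z)$ is a scalar function; let $\dd(M,N)$ be the
order of its zero at $z=1$. One has
$\dd(M,N)=\dd(N,M)=\dd(\du M,\du N)$. If $Z$ is a subquotient of $A\ot B$,
then multiplicativity gives
\begin{equation}\label{subadd}
 \dd(N,Z)\le\dd(N,A)+\dd(N,B).
\end{equation}
More precisely, the products of the normalized operators for $A$ and $B$
induce maps $N\ot Z\to Z\ot N$ and $Z\ot N\to N\ot Z$, and the difference
between the two sides of~\eqref{subadd} is the sum of their orders of
vanishing at $z=1$.

A simple module $B$ is called \emph{real} if $r_{B,B}$ is a scalar. The
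modules $V(l)$ are real, and so are the duals of real modules.

We will use the following observation of~\cite{KKKO}, as well as its
mirror image.
\begin{itemize}
\item[$(*)$] Let $N$ be simple, and let $P\subset M\ot N$ and
$P'\subset N\ot M'$ be submodules such that $P\ot M'\subset M\ot P'$. Then
$P=0$ or $P'=N\ot M'$.
\end{itemize}
Indeed, the image $N'$ of $\du M\ot P\to N$ is a submodule, and
$N'\ot M'\subset P'$. The next lemma is also taken from~\cite{KKKO}.

\begin{thm}{Lemma 2}
Let $A$ and $B$ be simple modules, one of which is real. Then every
nonzero submodule of $B\ot A$ contains $\im r_{A,B}$, and every proper
submodule is contained in $\ker r_{B,A}$. If $\dd(A,B)=0$, then $B\ot A$
is simple. If $\dd(A,B)=1$, then $\im r_{A,B}=\ker r_{B,A}$ is its only
nonzero proper submodule.
\end{thm}

\pr{Proof}
Assume that $B$ is real; the other case is the mirror image. Let
$P\subset B\ot A$ be a submodule. Naturality of the $R$-matrices between
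$B\ot A$ and $B$, together with $r_{B,B}=1$, gives
$$
 P\ot B\subset B\ot r_{A,B}^{-1}(P),\qquad
 B\ot r_{B,A}(P)\subset P\ot B.
$$
The first two assertions follow from $(*)$. If $\dd(A,B)=0$, then
$r_{A,B}$ is invertible. If $\dd(A,B)=1$, then the product of the two
operators has a simple zero at $z=1$, and this forces
$\im r_{A,B}=\ker r_{B,A}$. \Qed

In the last case we write $A\nabla B=\im r_{A,B}$. It is the only simple
quotient of $A\ot B$ and the only simple submodule of $B\ot A$. The
following rules are versions of those in~\cite{KKOP}.

\begin{thm}{Lemma 3}
Let $A$ be simple, $B$ real, $\dd(A,B)=1$, and $Z=A\nabla B$.

\textup{(i)} One has $\dd(Z,B)=0$.

\textup{(ii)} If $\dd(\du A,B)=0$ and $\dd(\du B,B)\le1$, then
$\dd(\du Z,B)=0$.

\textup{(iii)} If $A$ is real, then $Z$ is real.

\textup{(iv)} If $C$ is simple, $\dd(C,B)=1$ and $\dd(C,A)=0$, then
$\dd(Z,C\nabla B)=0$.
\end{thm}

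\pr{Proof}
(i) The bound~\eqref{subadd} is $1$. The product of $R$-matrices from
$B\ot(A\ot B)$ to $(A\ot B)\ot B$ equals $r_{B,A}\ot1$ at $z=1$. It
induces zero on $Z=(A\ot B)/\im r_{B,A}$, so the inequality is strict.

(ii) Put $N=\du^{-1}B$. We need $\dd(Z,N)=0$, and the bound is at most
$1$. By Lemma~2, the morphism $r_{B,N}$ is the composition
$B\ot N\to\kk\to N\ot B$. So the induced map
$Z\ot N\to N\ot Z\subset N\ot B\ot A$ vanishes provided that the
composition
$$
 A\rarrow A\ot N\ot B\xrightarrow{\ r_{A,N}\ot1\ }N\ot A\ot B
 \xrightarrow{\ 1\ot r_{A,B}\ }N\ot B\ot A
$$
does. By naturality with respect to $\kk\to N\ot B$, the morphism
$B\ot A\to B\ot A$ adjoint to this composition is a scalar. It factors
through $r_{A,B}$, which is not surjective, so the scalar is zero.

(iii) By (i) and its mirror image, $\dd(Z,B)=\dd(Z,A)=0$, so $Z\ot B$ and
$A\ot Z$ are simple. Let $\pi\colon A\ot B\to Z$ and
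$\iota\colon Z\to B\ot A$ be the projection and the embedding. The
morphisms
$$
 (1\ot\pi)(\iota\ot1)\colon Z\ot B\to B\ot Z,\qquad
 (\pi\ot1)(1\ot\iota)\colon A\ot Z\to Z\ot A
$$
are nonzero by $(*)$. Up to scalars they are therefore $r_{Z,B}$ and
$r_{A,Z}=r_{Z,A}^{-1}$. Multiplicativity gives, up to a scalar,
$$
 r_{Z,Z}\circ(1\ot\pi)(r_{A,Z}\ot1)=(\pi\ot1)(1\ot r_{Z,B})
$$
on $A\ot Z\ot B$. Both the surjection $(1\ot\pi)(r_{A,Z}\ot1)$ and the
right-hand side are equal to $(\pi\ot\pi)(1\ot\iota\ot1)$. Hence $r_{Z,Z}$
is a scalar.

(iv) Regard $Z$ as $(A\ot B)/\im r_{B,A}$, and $C\nabla B$ as
$\ker r_{B,C}\subset B\ot C$. The two products of four $R$-matrices
between $B\ot C$ and $A\ot B$ compose to a scalar with a zero of order
$2$. As $r_{B,B}=1$, their values at $z=1$ are
$$
 (r_{B,A}\ot r_{C,B})(1\ot r_{C,A}\ot1),\qquad
 (1\ot r_{A,C}\ot1)(r_{A,B}\ot r_{B,C}).
$$
The first one lands in $\im r_{B,A}\ot B\ot C$, and the second one kills
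$A\ot B\ot\ker r_{B,C}$. So each of them vanishes on our subquotients,
and the order drops by $2$. \Qed

For the vector representations we have the standard formulas
\begin{equation}\label{vector}
\begin{gathered}
 \du^2V(i)\simeq V(i-n),\qquad \dd(V(i),V(j))=\delta_{|i-j|,1},\\
 \dd(\du V(i),V(j))=\delta_{j,i}+\delta_{j,i-n}.
\end{gathered}
\end{equation}
They hold in every characteristic. The alternating tensors form a
one-dimensional submodule of $V(i)\ot\dots\ot V(i-n+1)$. Up to a shift of
the weights by $(1,\dots,1)$, this identifies $\du V(i)$ with the module
of alternating tensors in $V(i-1)\ot\dots\ot V(i-n+1)$, and in the same
way the dual of the latter with $V(i-n)$. The second formula is read off
from Jimbo's operator. For the third, both $R$-matrices are partial
transposes of Jimbo's operator, so they are linear in $z$ and their
product has at most two zeros. By Lemma~2 there are zeros corresponding to
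$j=i$ and $j=i-n$, where $\du V(i)\ot V(j)$ is reducible.

\smallskip
\pr{Proof of Main Lemma}
Fix the sequence of left mutations. Let $l$ be so large that
$\Hom(F,\O(l))\ne0$ and $\Ext^{>0}(F,\O(l))=0$ for all the members $F$ of
the intermediate collections and for the right mutations of their
neighbouring pairs.

For each intermediate collection $E_1,\dots,E_n$ we make the spaces
$\Hom(E_i,E_j)$ and $\Hom(E_i,\O(l))$ into modules, so that all
compositions, including those with $V(l)=\Hom(\O(l),\O(l+1))$, are
morphisms. For the initial collection this was done in Section~3. Suppose
that $L=L_EE'$ is a new member and $W=\Hom(E,E')$. For a bundle $F$
preceding $L$ and a bundle $F'$ following it, possibly $F'=\O(l)$, the
sequence~\eqref{mut} gives
\begin{align*} \Hom(F,L)&=\ker\bigl(W\ot\Hom(F,E)\rarrow\Hom(F,E')\bigr),\\
 \Hom(L,F')&=\operatorname{coker}\bigl(\Hom(E',F')\rarrow
   \Hom(E,F')\ot\du W\bigr).
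\end{align*}
Both arrows are morphisms of modules, so these formulas define the new
structures. The new compositions are induced by the old ones and by the
evaluation $\du W\ot W\to\kk$.

Now fix $l$, and put $E_{n+1}=\O(l)$ and $W_j=\Hom(E_j,E_{j+1})$ for
$1\le j\le n$. We prove by induction on the number of mutations that all
the $W_j$ are simple modules in $\W$, that $W_1,\dots,W_{n-1}$ are real,
and that
\begin{equation}\label{chain}
 \dd(\du^kW_p,W_j)\le
 \delta_{k,0}\,\delta_{|p-j|,1}+\delta_{k,1}\,\delta_{p,j}
 \qquad(k\ge0,\ p<n,\ j\le n).
\end{equation}
The simplicity of $W_n$ is the assertion of Main Lemma.

Initially $W_j=V(j)$ for $j<n$, and $W_n$ is a simple quotient of
$V(l-1)\ot\dots\ot V(n)$. So \eqref{chain} follows from \eqref{vector}
and~\eqref{subadd}.

Consider the left mutation of the pair $(E_i,E_{i+1})$, where $i<n$, and
put $B=W_i$. We claim that the new modules are
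$$
 W'_i=\du B,\qquad W'_j=W_j\nabla B\ \text{ for }|j-i|=1,\qquad
 W'_j=W_j\ \text{ for }|j-i|>1.
$$
Only the middle formula needs a proof. The module $W'_{i-1}$ is the kernel
of the composition map $B\ot W_{i-1}\to\Hom(E_{i-1},E_{i+1})$. Both the
map and its kernel are nonzero, because the evaluation maps
in~\eqref{mut} are surjective for the old and for the new collection. The
second sequence in~\eqref{mut} yields an exact sequence
$$
 0\rarrow\Hom(R_{E_{i+1}}E_i,\,E_{i+2})\rarrow W_{i+1}\ot B\rarrow
 W'_{i+1}\rarrow0
$$
with nonzero ends. For $i<n-1$ this holds because the mutated collections
are constructible, and for $i=n-1$ by the choice of $l$. So both tensor
products are reducible. By \eqref{chain} and Lemma~2, we have
$\dd(W_{i\pm1},B)=1$, and the claim follows.

Thus all the $W'_j$ are simple, and by Lemma~3(iii) they are real for
$j<n$. It remains to check~\eqref{chain} for them. If $p$ or $j$ differs
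from $i$ by at least $2$, it follows from~\eqref{subadd}, since $B$ and
$\du B$ contribute nothing. If $p=j=i$, nothing changes. If $p=i$ and
$|j-i|=1$, then
\begin{equation}\label{adjacent}
 \dd(\du^{k+1}B,\,W_j\nabla B)\le
 \dd(\du^{k+1}B,W_j)+\dd(\du^{k+1}B,B)\le\delta_{k,0}.
\end{equation}
Finally, let $|p-i|=1$ and $Z=W_p\nabla B$. Then $\dd(\du^kZ,B)=0$ for all
$k\ge0$: for $k=0,1$ this is Lemma~3(i) and~(ii), and for $k\ge2$ it
follows from~\eqref{subadd}. Together with~\eqref{adjacent}, this settles
the case $j=i$. If $|j-i|=1$ and $k\ge1$, then
$$
 \dd(\du^kZ,\,W_j\nabla B)\le\dd(\du^kZ,W_j)\le
 \dd(\du^kW_p,W_j)+\dd(\du^kB,W_j)\le\delta_{k,1}\,\delta_{p,j}.
$$
If $|j-i|=1$ and $k=0$, the required vanishing is Lemma~3(iii) for $j=p$
and Lemma~3(iv) for $j\ne p$. \Qed

\begin{thebibliography}{99}

\bibitem{AL}
R.~Anno, T.~Logvinenko. Spherical DG-functors.
\textit{J. Eur. Math. Soc.} \textbf{19} (2017).

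\bibitem{Be}
A.~Beilinson. Coherent sheaves on $\P^n$ and problems of linear algebra.
\textit{Funct. Anal. Appl.} \textbf{12} (1978).

\bibitem{Bon}
A.~Bondal. Representations of associative algebras and coherent sheaves.
\textit{Math. USSR Izv.} \textbf{34} (1990).

\bibitem{BP}
A.~Bondal, A.~Polishchuk. Homological properties of associative algebras:
the method of helices. \textit{Russian Acad. Sci. Izv. Math.} \textbf{42}
(1994).

\bibitem{Br}
M.~C.~Brambilla. Cokernel bundles and Fibonacci bundles.
\textit{Math. Nachr.} \textbf{281} (2008).

\bibitem{CP}
V.~Chari, A.~Pressley. \textit{A guide to quantum groups.}
Cambridge University Press, 1994.

\bibitem{Dr}
J.-M.~Dr\'ezet. Fibr\'es exceptionnels et suite spectrale de Beilinson
g\'en\'eralis\'ee sur $\P_2(\C)$. \textit{Math. Ann.} \textbf{275} (1986).

\bibitem{GR}
A.~Gorodentsev, A.~Rudakov. Exceptional vector bundles on projective
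spaces. \textit{Duke Math. J.} \textbf{54} (1987).

\bibitem{IU}
A.~Ishii, H.~Uehara. Autoequivalences of derived categories on the minimal
resolutions of $A_n$-singularities on surfaces.
\textit{J. Differential Geom.} \textbf{71} (2005).

\bibitem{Ji}
M.~Jimbo. A $q$-analogue of $U(\mathfrak{gl}(N+1))$, Hecke algebra, and
the Yang--Baxter equation. \textit{Lett. Math. Phys.} \textbf{11} (1986).

\bibitem{KKKO}
S.-J.~Kang, M.~Kashiwara, M.~Kim, S.-j.~Oh. Simplicity of heads and socles
of tensor products. \textit{Compos. Math.} \textbf{151} (2015).

\bibitem{KKOP}
M.~Kashiwara, M.~Kim, S.-j.~Oh, E.~Park. PBW theory for quantum affine
algebras. arXiv:2011.14253.

\bibitem{Kn}
H.~Knight. Spectra of tensor products of finite dimensional
representations of Yangians. \textit{J. Algebra} \textbf{174} (1995).

\bibitem{Li}
A.~Licata. On the 2-linearity of the free group.
\textit{Contemp. Math.} \textbf{684} (2017).

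\bibitem{Lu}
G.~Lusztig. \textit{Introduction to quantum groups.} Birkh\"auser, 1993.

\bibitem{Mc}
G.~McShane. Simple geodesics and a series constant over Teichm\"uller
space. \textit{Invent. Math.} \textbf{132} (1998).

\bibitem{MR}
V.~B.~Mehta, A.~Ramanathan. Homogeneous bundles in characteristic $p$.
\textit{Lecture Notes in Math.} \textbf{997} (1983).

\bibitem{No}
D.~Nogin. Helices on some Fano threefolds: constructivity of
semiorthogonal bases of $K_0$. \textit{Ann. Sci. \'Ecole Norm. Sup.}
\textbf{27} (1994).

\bibitem{NV}
A.~Nordskova, M.~Van den Bergh. Groups generated by spherical twists on K3
surfaces and full exceptional collections on Fano threefolds.
arXiv:2412.06023.

\bibitem{Pol}
A.~Polishchuk. Simple helices on Fano threefolds. arXiv:0710.4195.

\bibitem{Pos}
L.~Positselski. All strictly exceptional collections in
$\D^b_\coh(\P^m)$ consist of vector bundles. arXiv:alg-geom/9507014.

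\bibitem{ST}
P.~Seidel, R.~Thomas. Braid group actions on derived categories of
coherent sheaves. \textit{Duke Math. J.} \textbf{108} (2001).

\bibitem{Zu}
D.~Zube. The stability of exceptional bundles on three dimensional
projective space. In: \textit{Helices and vector bundles}, London Math.
Soc. Lecture Note Ser. \textbf{148} (1990).

\end{thebibliography}

\end{document}
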